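# Estimating the longest increasing subsequence with quasi-polynomial dependence on the error

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saks and Seshadhri estimate the length of the longest increasing subsequence of an $n$-element array to within $\delta n$ in time $(1/\delta)^{O(1/\delta)}\log^{O(1)}n$. We reduce this to $(1/\delta)^{O(\log(1/\delta))}\log^3 n$. A nonadaptive version of the algorithm makes $(\log n)^{O(\log(1/\delta))}$ queries for fixed $\delta$. This matches the lower bound of Newman and Varma up to the constant in the exponent.

## 1. Introduction

For $f:[n]\to\mathbb R$, let $\operatorname{lis}(f)$ be the length of a longest nondecreasing subsequence. Put $\operatorname{loss}(f)=n-\operatorname{lis}(f)$, and let $\varepsilon_f=\operatorname{loss}(f)/n$ be the distance to monotonicity. Array accesses, comparisons, arithmetic operations, and uniform draws from an integer interval take unit time. We assume $n\ge4$.

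### Previous results

Parnas, Ron and Rubinfeld [PRR] and Ailon, Chazelle, Comandur and Liu [ACCL] approximate $\varepsilon_f$ within a factor arbitrarily close to 2. Saks and Seshadhri [SS] estimate $\operatorname{lis}(f)$ with error $\tau\operatorname{loss}(f)+\delta n$ in time
$$(1/(\tau\delta))^{O(1/\tau)}\log^{O(1)}n .$$
This gives additive error $\delta n$ in time $(1/\delta)^{O(1/\delta)}\log^{O(1)}n$. To my knowledge, this exponential dependence on $1/\delta$ has not been improved for general arrays.

Later work [RSSS, MS, NV, ANSS] treats the case $\operatorname{lis}(f)\ge\lambda n$ for small $\lambda$, with approximation factors that grow with $1/\lambda$. Andoni, Shekel Nosatzki, Sinha and Stein [ANSS] obtain a factor $1/\lambda^{o(1)}$ in time $n^{o(1)}/\lambda$, and ask whether $1+\epsilon$ is possible in that time. For a factor $1+\epsilon$, the bound of [SS] is sublinear only when $\lambda=\Omega(\log\log n/\log n)$.

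Newman and Varma [NV] prove that, for fixed $\delta$, nonadaptive algorithms with additive error $\delta n$ need $(\log n)^{\Omega(\log(1/\delta))}$ queries. Their nonadaptive upper bound is $\tilde O(r/\delta^3)$ for arrays with $r$ distinct values, which is not sublinear for general arrays.

### New results

**Theorem 1.** For $\tau,\delta\in(0,1/2]$, there is a randomized algorithm with running time
$$(1/(\tau\delta))^{O(\log(1/\tau))}\log^3 n$$
whose output $A$ satisfies, with probability at least $0.95$,
$$\operatorname{lis}(f)-\tau\operatorname{loss}(f)-\delta n\le A\le\operatorname{lis}(f).$$

**Corollary 2.** Let $\delta,\epsilon,\tau\in(0,1/2]$. Each of the following can be done with probability at least $3/4$.

1. Estimate $\operatorname{lis}(f)$ to within $\delta n$ in time $(1/\delta)^{O(\log(1/\delta))}\log^3n$.
2. Given that $\operatorname{lis}(f)\ge\lambda n$, approximate it within a factor $1+\epsilon$ in time $n^{o(1)}$, provided $\epsilon\lambda\ge2^{-o(\sqrt{\log n})}$.
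3. Approximate $\varepsilon_f>0$ within a factor $1+\tau$ in time $(1/(\tau\varepsilon_f))^{O(\log(1/\tau))}\log^3n$.

Parts 1 and 3 reduce the exponents $O(1/\delta)$ and $O(1/\tau)$ in the two main theorems of [SS] to their logarithms. Part 2 answers the question of [ANSS] in the stated range.

**Theorem 3.** For $\delta\in(0,1/2]$, a nonadaptive algorithm estimates $\operatorname{lis}(f)$ to within $\delta n$, with probability at least $0.9$, using
$$2^{O(\log^3(1/\delta))}(\log n)^{O(\log(1/\delta))}$$
queries.

Together with [NV], this shows that the nonadaptive query complexity for small fixed $\delta$ is $(\log n)^{\Theta(\log(1/\delta))}$. Whether an adaptive algorithm can run in time $\operatorname{poly}(1/\delta,\log n)$ is not settled here. Constants have not been optimized.

### Method and credits

As in [SS], we repeatedly turn an estimator for sub-boxes of the input into a better one. In [SS], the coefficient of the loss after $r$ rounds is $O(1/r)$. Here it is $O(0.99^r)$. There are two ingredients.

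* We reduce the problem to packing weighted intervals in a random hierarchy. Each weight is computed from sub-boxes. The sub-boxes of some nearly optimal packing carry, up to a small additive error, at most $0.98$ of the original loss (Sections 4 and 5).
* The hierarchy is too deep to evaluate by sampling level by level. Instead we keep upper bounds on the values of all its nodes. A constant number of nested sampling steps shrinks all their errors by a constant factor (Section 3).

Boxes, value nets, chains of grid boxes, and the two-term error bound come from [SS]. The inversion argument in Lemma 9 goes back to [EKKRV, ACCL]. The hierarchy resembles a skip list [P]. Section 3 is inspired by iterative dual methods for optimal stopping, namely the supersolution iteration of Chen and Glasserman [CGl] and the expansion of Chen and Goldberg [CGo]. The proofs below use no outside result other than Hoeffding's inequality.

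## 2. Conventions

Break ties in $f$ by position, so that all values are distinct. Positions $p<q$ are *inverted* if $f(p)>f(q)$. For a function $g$ on positions, write $g(I)=\sum_{x\in I}g(x)$.

A *box* $R=(X,Y)$ consists of an interval $X\subseteq[n]$ and an interval $Y$ of values. Its *points* are $P=\{x\in X:f(x)\in Y\}$. Let $\operatorname{lis}(R)$ be the size of a largest increasing subset of $P$, and let $\operatorname{loss}(R)=|P|-\operatorname{lis}(R)$.

For a sufficiently large absolute constant $C_0\ge30$, set
$$\rho=\lceil100\ln(5/\tau)\rceil,\qquad 1/\eta=\lceil C_02^\rho/\delta\rceil,\qquad B=4/\eta,\qquad M=B^3/\eta,\qquad K=M/\eta .$$
Throughout, **poly** means $(1/\eta)^{O(1)}$ with absolute constants. In particular, poly does not depend on $n$.

**Lemma 4 (covering).** Give the positions nonnegative weights. Every finite family of intervals has a pairwise disjoint subfamily carrying at least half the weight of the union of the family.

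*Proof.* Take a minimal subfamily with the same union, sorted by left endpoint. Its odd-numbered members are pairwise disjoint, and so are its even-numbered members. Take the heavier class. ∎

### Randomness

The algorithm consists of procedures arranged in a fixed order, each calling only earlier ones. A procedure is *efficient* if it uses poly operations and poly calls. Each pair (procedure, argument) has its own independent random choices. These are generated when first needed and then stored, so repeated calls give the same answer.

The random choices are grouped into finitely many ordered *trials*. Each trial has a success condition, which depends on its own choices and on earlier trials. Given any successful outcomes of the earlier trials, it will fail with probability at most $\beta=2^{-1/\eta}$.

Most trials are *estimates*. Suppose $g$ is computed by earlier procedures and $|g|\le$ poly. By Hoeffding's inequality, poly uniform samples from an interval $I$ approximate $g(I)$ within $|I|/\mathrm{poly}$, except with probability $\beta$. By shifting the result we can make it an underestimate or an overestimate.

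The estimates in Lemma 9 are called *window trials*. For these alone we take $O(\log\log n)$ times as many samples, making the failure probability at most $\beta/\log^2n$.

The following lemma avoids a union bound over all possible arguments.

**Lemma 5.** Suppose the output is correct whenever all trials, for all arguments, succeed. Suppose every execution reads choices of at most $m\log^2n$ window trials and at most $m$ other trials. Then the error probability is at most $2m\beta$.

*Proof.* Generate all choices in advance and go through the trials in order. If a trial fails, given the already corrected earlier trials, *correct* it by substituting successful choices. The execution on the corrected choices has a correct output.

Fix a trial and condition on the original choices of all other trials. This determines whether the original execution reads the trial. The conditional probability that the trial is corrected is at most its failure bound. Hence the expected number of corrected trials read by the original execution is at most $2m\beta$. If there are none, the two executions coincide. ∎

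In the correctness proofs we therefore assume that all trials succeed.

## 3. Packing intervals in a hierarchy

A *hierarchy* on an interval $X$ is a rooted forest whose *nodes* are subintervals of $X$, subject to the following conditions.

* Each node is partitioned into at most poly nonempty intervals, called its *slots*.
* The roots are pairwise disjoint. The children of a node are pairwise disjoint, and each lies in one of its slots.
* Every position lies in at most $k=K+1$ nodes.

Distinct nodes may be equal as sets. We assume a procedure $\mathrm{Path}(x)$ that lists the nodes containing $x$, from the top down, with their slots.

A *run* of a node is a nonempty union of consecutive slots. Each run $I$ has a weight $0\le w(I)\le|I|$, computed by an earlier procedure. Let $V(Q)$ be the maximum total weight of pairwise disjoint runs of $Q$ and its descendants.

For a function $U$ on nodes and a slot $s$ of $Q$, let $U[s]$ be the sum of $U$ over the children of $Q$ in $s$. Write $U[\cdot]$ for the vector of these sums, and $U[X]$ for the sum of $U$ over the roots. We have
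$$U[s]=\sum_{x\in s}U(Q_x)/|Q_x|, \tag{1}$$
where $Q_x$ is the child containing $x$, and the term is zero if there is no such child. So $U[s]$, and likewise $U[X]$, can be estimated whenever $|U(Q)|\le\mathrm{poly}\cdot|Q|$ for all $Q$.

A *plan* for $Q$ is a partition of $Q$ into parts, each designated either a *chosen run* or a single *free slot*. For a real vector $u$ indexed by the slots, the $u$-value of a plan is
$$\sum_{I\text{ chosen}}w(I)+\sum_{s\text{ free}}u_s .$$
Let $T_Q(u)$ be the maximum $u$-value. Define $T_E(u)$ in the same way for plans of a run $E$ of $Q$. Dynamic programming computes these quantities efficiently.

The operator $T_Q$ is monotone, and $T_Q(u+d)\le T_Q(u)+\sum_sd_s$ for $d\ge0$. Also $V(Q)=T_Q(V[\cdot])$.

Call $U$ a *supersolution* if $U(Q)\ge T_Q(U[\cdot])$ for every node $Q$. By induction from the leaves, a supersolution satisfies $U\ge V$.

Put $\zeta=\eta/(50000k)$. We first show that sampling errors of this size can be repaired.

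**Lemma 6 (repair).** Suppose that for all nodes $Q$,
$$T_Q(U^*[\cdot])\le U^*(Q)+\zeta|Q|,\qquad |\widehat U(Q)-U^*(Q)|\le\zeta|Q| .$$
Let $k_Q$ be $k$ minus the number of proper ancestors of $Q$. Then $U'(Q)=\widehat U(Q)+3k_Q\zeta|Q|$ is a supersolution, and $U'(Q)\le U^*(Q)+4k\zeta|Q|$.

*Proof.* We have $1\le k_Q\le k$, which gives the upper bound. Each slot $s$ of $Q$ satisfies $U'[s]\le U^*[s]+(3k_Q-2)\zeta|s|$. Hence
$$T_Q(U'[\cdot])\le U^*(Q)+(3k_Q-1)\zeta|Q|\le U'(Q).\qquad∎$$

The next lemma concerns a single node. When the slot values decrease slightly, the slots of a certain set $Z$ stay free. On the other slots, a constant fraction of a larger decrease can be avoided. For a vector $d$, write $d(Z)$ for its sum over the slots in $Z$.

**Lemma 7.** Given a node $Q$, a vector $u$ and a vector $h\ge0$, one can efficiently compute a set $Z$ of slots such that:

* **(a)** if $0\le d\le h/10$, then $T_Q(u-d)\le T_Q(u)-d(Z)$;
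* **(b)** if $0\le d\le h$, then $T_Q(u-d)\ge T_Q(u)-d(Z)-\frac45h(Z^c)$.

*Proof.* Fix an optimal plan $\pi_0$ for $u$. Call a run $E$ *loose* if it is a union of parts of $\pi_0$ and
$$T_E(u-h)\ge T_E(u)-\tfrac35h(E).$$
Let $Z$ be the set of slots lying in no loose run. We use repeatedly that an optimal plan is optimal on every run that is a union of its parts.

(a) Let $\pi$ be optimal for $u-d$. It suffices to show that every $s\in Z$ is free in $\pi$. Suppose $s\in Z$ is not. Cut $Q$ at all boundaries common to $\pi$ and $\pi_0$, and let $E$ be the resulting run containing $s$.

A slot that is free in both plans forms such a run by itself, so no slot of $E$ is free in both. Therefore, in one of the two plans, the free slots of $E$ have total $h$-weight at most $h(E)/2$.

On $E$, the plan $\pi_0$ has $u$-value $T_E(u)$. The plan $\pi$ has $u$-value at least $T_E(u-d)\ge T_E(u)-h(E)/10$. It follows that
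$$T_E(u-h)\ge T_E(u)-\left(\tfrac1{10}+\tfrac12\right)h(E).$$
So $E$ is loose, contradicting $s\in Z$.

(b) By Lemma 4, choose disjoint loose runs of total $h$-weight at least $h(Z^c)/2$. On each of them, replace $\pi_0$ by an optimal plan for $u-h$. Compare the $(u-d)$-value of the resulting plan with the $u$-value of $\pi_0$. Each selected run $E$ loses at most $\frac35h(E)$. Every other slot $s$ loses at most $d_s\le h_s$. The total is at most $d(Z)+h(Z^c)-\frac25\cdot\frac12h(Z^c)$. ∎

**Lemma 8 (contraction).** Let $e$ be a function on positions with $\eta/100\le e(x)\le30$. Let $U$ be a supersolution with $U(Q)\le V(Q)+e(Q)$ for all $Q$. Given procedures for $U$, $e$, $w$ and Path, a constant number of further efficient procedures compute a supersolution $U'$ with
$$U'(Q)\le V(Q)+0.96\,e(Q)\qquad\text{for all }Q .$$

*Proof.* **Construction.** For each slot $s$ of each node $Q$, take estimates satisfying
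$$U[s]-\zeta|s|\le u_s\le U[s],\qquad e(s)\le h_s\le e(s)+\zeta|s| .$$
Let $Z=Z_Q$ be given by Lemma 7, and put
$$a(Q)=U(Q)-T_Q(u),\qquad \alpha(Q)=a(Q)\Big/\sum_sh_s .$$
Since $U$ is a supersolution, $a(Q)\ge0$.

For $x\in Q$, define $\phi_Q(x)=\alpha(Q)+\phi_{Q'}(x)$ if $x$ lies in a child $Q'$ whose slot belongs to $Z_Q$. Otherwise define $\phi_Q(x)=\alpha(Q)$. Set
$$F(Q)=\sum_{x\in Q}e(x)\min\{\tfrac1{10},\phi_Q(x)\},\qquad U^*=U-F .$$
The value $\phi_Q(x)$ is a sum of at most $k$ terms along $\mathrm{Path}(x)$. Each term, and each set $Z$, is computed from the old function $U$, so there is no nesting of estimates along the path. Thus $F(Q)$ can be estimated efficiently within $\zeta|Q|$. We obtain $U'$ by applying Lemma 6 to the resulting estimate of $U^*$.

**The hypothesis of Lemma 6 holds.** By definition, $0\le F[s]\le h_s/10$ and
$$F(Q)\le a(Q)+\sum_{s\in Z}F[s].$$
Lemma 7(a) gives
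$$T_Q(U^*[\cdot])\le T_Q(u-F[\cdot])+\zeta|Q|\le U(Q)-a(Q)-\sum_{s\in Z}F[s]+\zeta|Q|\le U^*(Q)+\zeta|Q| .$$

**The error contracts.** Let $D=U-V$, so that $0\le D[s]\le h_s$. We have $V(Q)\ge T_Q(u-D[\cdot])$. Lemma 7(b) therefore gives
$$D(Q)\le a(Q)+\sum_{s\in Z_Q}D[s]+\tfrac45\sum_{s\notin Z_Q}e(s)+\zeta|Q| . \tag{2}$$

Fix a node $Q_0$ and explore downward, starting by visiting $Q_0$. A visited node $Q$ is *terminal* if the sum of $\alpha$ along the path from $Q_0$ to $Q$, inclusive, exceeds $1/10$. Otherwise $Q$ is *expanded*, and we visit its children in the slots of $Z_Q$.

Let $\Theta$ be the union of the terminal nodes. On $\Theta$ we have $\phi_{Q_0}>1/10$, so
$$F(Q_0)\ge e(\Theta)/10 . \tag{3}$$
The expanded nodes containing any one position have total $\alpha$ at most $1/10$. Since $a(Q)\le\alpha(Q)(e(Q)+\zeta|Q|)$, we get
$$\sum_{Q\text{ expanded}}a(Q)\le\tfrac1{10}\bigl(e(Q_0)+\zeta|Q_0|\bigr).$$

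Apply (2) at the expanded nodes and $D(Q)\le e(Q)$ at the terminal nodes. The terminal nodes and the slots outside $Z_Q$ of expanded nodes $Q$ are pairwise disjoint. Therefore
$$D(Q_0)\le\tfrac1{10}e(Q_0)+e(\Theta)+\tfrac45\bigl(e(Q_0)-e(\Theta)\bigr)+2k\zeta|Q_0| .$$
Averaging this with $D(Q_0)\le e(Q_0)$ gives
$$D(Q_0)\le0.95\,e(Q_0)+0.1\,e(\Theta)+k\zeta|Q_0|.$$
By (3) and Lemma 6,
$$U'(Q_0)-V(Q_0)\le0.95\,e(Q_0)+5k\zeta|Q_0|\le0.96\,e(Q_0).\qquad∎$$

## 4. Windows and staircases

Fix a box $R=(X,Y)$ with point set $P$. Everything in this section and the next is defined separately for each box. For the analysis only, fix a largest increasing set $L\subseteq P$. Let $\operatorname{inv}_p(J)$ be the number of points of $P\cap J$ inverted with $p$.

**Lemma 9.** Using $\mathrm{poly}\cdot\log n$ window trials per point, one can compute for each $p\in P$ an interval $W(p)\subseteq X$ containing $p$, its *window*, such that:

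* **(a)** inverted points have intersecting windows;
* **(b)** if $|W(p)|>1$, then $\operatorname{inv}_p(W(p))\ge\frac12|P\cap W(p)|-\eta|W(p)|$.

*Proof.* Put $\Delta_p(J)=\operatorname{inv}_p(J)-\frac12|P\cap J|$. Each position contributes $0$ or $\pm\frac12$ to this quantity.

Consider the intervals of lengths $\lfloor(1+\eta)^i\rfloor$, $i\ge0$, that begin or end at $p$, intersected with $X$. There are $O(\eta^{-1}\log n)$ such *candidates*. For each candidate $J$, estimate $\Delta_p(J)$ within $\eta|J|/4$, and accept $J$ if the estimate is at least $-\frac34\eta|J|$. Let $W(p)$ be the union of $\{p\}$ and the accepted candidates.

An accepted $J$ has $\Delta_p(J)\ge-\eta|J|$. If $W(p)$ is the union of accepted candidates $J^-$ and $J^+$ on the two sides of $p$, then
$$\Delta_p(W(p))=\Delta_p(J^-)+\Delta_p(J^+)+\tfrac12\ge-\eta|W(p)| .$$
This proves (b).

Suppose $p<q$ are inverted. Every point of $P\cap[p,q]$ is inverted with $p$ or with $q$. So, say, $\Delta_p([p,q])\ge0$; the other case is symmetric. Some candidate $J\supseteq[p,q]$ of $p$ has at most $\eta|J|$ additional positions. Then $\Delta_p(J)\ge-\eta|J|/2$, so $J$ is accepted and $q\in W(p)$. ∎

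Let $N=\{p\in P:|W(p)|>1\}$. By (a), the set $P\setminus N$ is increasing.

Apply Lemma 4 to the windows of the points of $N\cap L$, giving weight 1 to each point of $P$. A point inverted with a point of $L$ lies outside $L$. So (b) gives $\operatorname{loss}(R)\ge\frac14|N\cap L|-\eta|X|$. Since also $|N\setminus L|\le\operatorname{loss}(R)$,
$$|N|\le5\operatorname{loss}(R)+4\eta|X| . \tag{4}$$

### Weights of intervals

For an interval $I\subseteq X$, let $P_I=\{p\in P:W(p)\subseteq I\}$. Divide $I$ into $\min(M,|I|)$ intervals, its *columns*, whose lengths differ by at most one.

Draw poly uniform positions from $I$. Those in $P_I$ form the *net* of $I$. This trial succeeds if any $t=\lceil\eta|I|/M\rceil$ points of $P_I$ that are consecutive in value order include a net point.

To bound the failure probability, split $P_I$ in value order into groups of size $\lceil t/2\rceil$. Any $t$ consecutive points contain a full group. There are at most $2M/\eta$ full groups, and a draw hits a given one with probability at least $\eta/(2M)$. So poly draws suffice.

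A *cell* of $I$ is a box $(C,[f(p),f(q)])$, where $C$ is a column and $p,q$ are net points with $f(p)\le f(q)$. Its points belong to $P$. A *staircase* is a possibly empty set of cells in distinct columns whose value intervals are disjoint and increase from left to right.

For a function $A$ on boxes with $0\le A\le\operatorname{lis}$, define
$$w_A(I)=\max_{\text{staircases }\mathcal C\text{ of }I}\ \sum_{c\in\mathcal C}A(c).$$
There are poly cells, so dynamic programming computes $w_A(I)$ efficiently from $A$. Clearly $0\le w_A(I)\le|P\cap I|$.

If $I$ lies entirely to the left of $I'$, Lemma 9(a) shows that all values of $P_I$ are below all values of $P_{I'}$. Hence increasing sets chosen in staircases of disjoint intervals can be concatenated. For pairwise disjoint intervals this gives
$$\sum_Iw_A(I)\le\operatorname{lis}(R). \tag{5}$$

## 5. A random hierarchy

### Construction

Let $j_{\max}\ge1$ be least with $B^{j_{\max}}\ge|X|$. We define nested partitions of $X$ into *pieces*. Level $j_{\max}$ has the single piece $X$, and level 0 consists of the singletons. For $1\le j<j_{\max}$, level $j$ refines level $j+1$ by two independent kinds of *level-$j$ cuts*.

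1. Tile the integers by blocks of length $B^j$. Draw a uniform position $z$ from each block, and cut between $z-1$ and $z$ if $z\in P$.
2. Tile the integers by blocks of length $B^j/\eta$. Draw a uniform position $z$ from each block, and cut between $z-1$ and $z$.

Pieces at different levels are regarded as distinct. The slots of a piece of level $j\ge1$ are the pieces of level $j-1$ inside it. A piece of level 0 is its own only slot.

Cuts of the second kind ensure that a piece $Q$ of level $j$ satisfies
$$|Q|\le2B^j/\eta=B^{j+1}/2 . \tag{6}$$
Thus $Q$ has $O(B^2)$ slots, and they are determined by $O(B^2)$ draws.

The *home* of $p\in P$ is the piece of lowest level containing $W(p)$. Independently for each piece $Q$, draw $M$ uniform positions from $Q$. *Mark* $Q$ if one of them is a point whose home is $Q$.

The nodes of the hierarchy are the marked pieces that either have level 0 or have fewer than $K$ marked proper ancestors. The parent of a node is its nearest proper ancestor that is a node. This is a hierarchy in the sense of Section 3.

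To compute $\mathrm{Path}(x)$, descend through the $O(\log n)$ pieces containing $x$. Each takes poly operations and $M$ window computations.

### The loss shrinks

**Lemma 10.** For each outcome of the construction, one can choose pairwise disjoint runs and a staircase in each, with the following property. If $\mathcal C$ is the set of all their cells, then
$$\xi=\operatorname{lis}(R)-\sum_{c\in\mathcal C}\operatorname{lis}(c),\qquad \sigma=\sum_{c\in\mathcal C}\operatorname{loss}(c)$$
lie in $[0,|X|]$ and satisfy
$$\mathbb E\,\xi\le5\eta|X|,\qquad \mathbb E\,\sigma\le0.98\operatorname{loss}(R)+3\eta|X| .$$
The expectations are over the cuts and marks, with the windows and nets fixed.

*Proof.* Call $p\in L$ *regular* if $|W(p)|\ge B^{j-2}$, where $j$ is the level of its home. For a piece $Q$, let $H_Q$ be the union of the slots of $Q$ that meet the window of some regular point with home $Q$.

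Call $Q$ *open* if it is not contained in $H_{Q'}$ for any marked proper ancestor $Q'$. A piece lies in a single slot of each proper ancestor. Hence the sets $H_Q$ of the open marked pieces are pairwise disjoint.

Let $\mathcal I$ consist of the maximal intervals of the sets $H_Q$, where $Q$ ranges over the open nodes. These are our disjoint runs.

**Step 1: most windows of $L$ lie in a run of $\mathcal I$.** Suppose $p\in L$ is regular and lies in at most $K$ marked pieces. All those pieces are then nodes. If the home of $p$ is open and marked, $W(p)$ lies in a run of $\mathcal I$. If the home is not open, take its highest marked proper ancestor $Q'$ such that $H_{Q'}$ contains it. This ancestor is open, so again $W(p)$ lies in a run of $\mathcal I$. There remain three kinds of exception.

*Irregular points.* The window of an irregular point $p$ is split by a cut of some level $i$ with $B^i>B|W(p)|$. A given gap receives a level-$i$ cut with probability at most $2/B^i$. Summing over the gaps of $W(p)$ and over these $i$, the point is irregular with probability at most $4/B=\eta$.

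For the other two kinds, condition on the cuts. Let $n_Q$ be the number of points of $P$ with home $Q$. The probability that $Q$ is marked is $\mu_Q=1-(1-n_Q/|Q|)^M$. The union bound, and the probability of exactly one hit, give
$$(1-\mu_Q)\,Mn_Q\le\mu_Q|Q|\le Mn_Q . \tag{7}$$

*Points in more than $K$ marked pieces.* By (7), the expected total length of the marked pieces is at most $M|X|$. So the expected number of these points is at most $M|X|/K=\eta|X|$.

*Regular points whose home is open and unmarked.* If $H_Q\neq\emptyset$, then regularity and (6) give $|Q|\le B^3|H_Q|$. Whether $Q$ is open is independent of its own mark. By (7), the expected number of these points is at most
$$\sum_{Q:H_Q\ne\emptyset}\Pr[Q\text{ open}]\,(1-\mu_Q)n_Q\le\frac{B^3}M\,\mathbb E\sum_{Q\text{ open, marked}}|H_Q|\le\eta|X| .$$

Thus the expected number of $p\in L$ whose window lies in no run of $\mathcal I$ is at most $3\eta|X|$.

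**Step 2: the staircases.** For $I\in\mathcal I$ and a column $C$ of $I$, put $L_C=L\cap P_I\cap C$. If $L_C\ne\emptyset$, consider the net values in $[\min f(L_C),\max f(L_C)]$. If there are any, take the cell in column $C$ spanned by the smallest and the largest. These cells form a staircase.

By the net property, at most $2(t-1)\le2\eta|I|/M$ points of $L_C$ are missed in each column. With Step 1, this proves $\mathbb E\,\xi\le5\eta|X|$. We have $\xi\ge0$ by (5), and the other range bounds are immediate.

Since $L$ is increasing, the cells have the following property.

> $(*)$ If a point of a chosen cell is inverted with $p\in L$, then $p$ lies in the column of that cell.

Let $S$ be the set of points of $P\setminus L$ in the chosen cells. Then $\sigma\le|S|$. We bound $\mathbb E|S|$ by comparing it with the number of points of $P\setminus L$ outside the cells.

**Step 3: an upper bound on $\mathbb E|S|$.** Call a piece $Q$ of level $j\ge1$ *exposed* if it is not contained in $H_{Q'}$ for any proper ancestor $Q'$, marked or not. This depends only on the cuts of levels at least $j$.

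A run of $\mathcal I$ at level 0 is a single point of $L$. A piece of positive level that is not exposed lies in $H_{Q'}$ for an exposed ancestor $Q'$. Therefore
$$S\subseteq\bigcup_{Q\text{ exposed}}(P\cap H_Q). \tag{8}$$

For an exposed piece $Q$ of level $j$, call $p\in L\cap N$ a *witness for $Q$* if $W(p)\subseteq Q$ and $|W(p)|\ge B^{j-2}$. Let $\Omega_Q$ be the union of the windows of its witnesses, and let $\Omega=\bigcup_Q\Omega_Q$. Put $\nu(J)=|P\cap J|+\eta|J|$. We claim that
$$\mathbb E\bigl[\,|P\cap H_Q|\ \big|\ \text{cuts of levels}\ge j\,\bigr]\le4\nu(\Omega_Q). \tag{9}$$

For $j=1$ we have $H_Q=\Omega_Q$. For $j\ge2$, put $\ell=B^{j-1}$. Every slot of $H_Q$ meets, but does not contain, the window of a witness. So it is adjacent to a level-$(j-1)$ cut made at some $z\in\Omega_Q$. A cut of the first kind is made at $z$ with probability $1_P(z)/\ell$, and one of the second kind with probability $\eta/\ell$.

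Condition on either of these events. The block of length $\ell$ containing $z$ has at most $\ell$ points, and the first-kind draws in the other blocks are unaffected. On either side of this block, the $i$-th nearest point of $P$ can lie in a slot adjacent to the cut only if none of the $i-1$ nearer points on that side is drawn. If $i_1,i_2,\dots$ of those points lie in the successive blocks, this has probability
$$\prod_b(1-i_b/\ell)\le\exp(-(i-1)/\ell).$$
The sum over $i$ is at most $\ell+1$. So the two adjacent slots contain at most $3\ell+2\le4\ell$ points in expectation. Summing over $z\in\Omega_Q$ and both kinds of cut proves (9).

Next, each position $x$ lies in $\Omega_Q$ for at most three exposed pieces $Q$. Indeed, take the highest such piece, of level $j$, and a witness $p$ with $x\in W(p)$. The home of $p$ has level $i\le j$, so $p$ is regular. By (6), $i\ge j-2$. Every piece of level below $i$ that contains $x$ lies in the set $H$ of this home, so it is not exposed.

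Combining this with (8) and (9),
$$\mathbb E|S|\le12\,\mathbb E\,\nu(\Omega). \tag{10}$$

**Step 4: many points of $\Omega$ lie outside the cells.** Let $p$ be a witness for an exposed piece $Q$. If $p$ lies in a run $I\in\mathcal I$, that run cannot come from a proper ancestor of $Q$, because $Q$ is exposed. Hence $I\subseteq Q$. The column containing $p$ therefore has at most
$$|Q|/M\le B^3|W(p)|/M=\eta|W(p)|$$
positions other than $p$.

By Lemma 9(b) and $(*)$, whether or not $p$ lies in a run, $W(p)$ contains at least
$$\tfrac12|P\cap W(p)|-2\eta|W(p)|$$
points that are inverted with $p$ and lie in no chosen cell. These points belong to $P\setminus(L\cup S)$. Applying Lemma 4 to the windows of all witnesses gives
$$\operatorname{loss}(R)-|S|\ge\tfrac14|P\cap\Omega|-2\eta|X| .$$
So $\nu(\Omega)\le4(\operatorname{loss}(R)-|S|)+9\eta|X|$. Substituting in (10),
$$49\,\mathbb E|S|\le48\operatorname{loss}(R)+108\eta|X| .$$
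Since $48/49<0.98$, the lemma follows. ∎

We give each box poly independent hierarchies, and treat all their random choices together as one trial. It succeeds if the averages of $\xi$ and $\sigma$ over these hierarchies satisfy
$$\bar\xi\le6\eta|X|,\qquad\bar\sigma\le0.98\operatorname{loss}(R)+4\eta|X| . \tag{11}$$
By Lemma 10 and Hoeffding's inequality, poly hierarchies make the failure probability at most $\beta$. The algorithm does not need to check this condition.

## 6. The algorithm

For $0\le r\le\rho$, put
$$\gamma_r=5(0.99)^r,\qquad\eta_r=30\cdot2^r\eta .$$
Then $\gamma_\rho\le\tau$ and $\eta_\rho\le\delta$. We construct nonnegative functions $A_0,\dots,A_\rho$ such that every box $R=(X,Y)$ satisfies
$$\operatorname{lis}(R)-\gamma_r\operatorname{loss}(R)-\eta_r|X|\le A_r(R)\le\operatorname{lis}(R). \tag{12}$$
The algorithm outputs $A_\rho([n],\mathbb R)$. All other values are computed only on demand.

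Let $A_0(R)$ be an underestimate of $|P\setminus N|$ within $\eta|X|$, replaced by zero if negative. Since $P\setminus N$ is increasing, (4) gives (12) for $r=0$.

Now suppose $A_0,\dots,A_r$ have been constructed, with $r<\rho$. Fix a box $R$ and one of its hierarchies. The same windows, nets and hierarchies are used in every round.

Write $w_r=w_{A_r}$ and $w_*=w_{\operatorname{lis}}$, and let $V_r$ and $V_*$ be the corresponding packing values. The starred quantities are used only in the analysis. Put
$$e_r(x)=\gamma_r1_N(x)+\eta_r ,$$
where $N$ is the set defined for $R$.

Because $P\setminus N$ is increasing, a cell in column $C$ has loss at most $|N\cap C|$. Applying (12) to the cells gives, on all runs and nodes respectively,
$$w_r\le w_*\le w_r+e_r,\qquad V_r\le V_*\le V_r+e_r . \tag{13}$$

Each round starts from the supersolution of the previous round. This is why a constant number of contractions per round is enough.

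**Lemma 11.** With a constant number of further efficient procedures in round $r$, one can compute a supersolution $U_r$ for the weights $w_r$ such that $U_r\le V_r+e_r/500$ on all nodes.

*Proof.* We first find a supersolution $U^*\le V_r+4e_r$ that can be estimated.

For $r=0$, take $U^*(Q)=|P\cap Q|$. This is a supersolution because $w_0(I)\le|P\cap I|$. Each $p\in P\setminus N$ is a node of level 0 with $w_*(\{p\})=1$. Hence
$$U^*(Q)\le V_*(Q)+|N\cap Q|\le V_0(Q)+2e_0(Q).$$

For $r\ge1$, take $U^*(Q)=U_{r-1}(Q)+e_{r-1}(Q)$. By (13), $w_r\le w_{r-1}+e_{r-1}$. Also $U^*[s]\le U_{r-1}[s]+e_{r-1}(s)$. So passing from $(w_{r-1},U_{r-1})$ to $(w_r,U^*)$ raises the value of any plan for $Q$ by at most $e_{r-1}(Q)$. Thus $U^*$ is a supersolution for $w_r$. Since $e_{r-1}\le e_r/0.99$,
$$U^*\le V_*+2e_{r-1}\le V_r+4e_r .$$

Estimate $U^*(Q)$ within $\zeta|Q|$ and apply Lemma 6. The result is a supersolution that is at most $V_r+5e_r$. Now apply Lemma 8 successively with $e=5(0.96)^ie_r$ for $i=0,\dots,199$. All these functions take values in $[\eta/100,30]$, and $5(0.96)^{200}<1/500$. ∎

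Let $\bar U$ be the average of $U_r[X]$ over the hierarchies of $R$. As in (1), the quantity
$$\bar U-e_r(X)/500$$
is a sum over $x\in X$ of bounded, efficiently computable terms. Define $A_{r+1}(R)$ to be an underestimate of it within $\eta|X|$, replaced by zero if negative.

### Correctness

By Lemma 11 and (5), every hierarchy satisfies
$$U_r[X]-e_r(X)/500\le V_r[X]\le\operatorname{lis}(R).$$
Hence $A_{r+1}(R)\le\operatorname{lis}(R)$.

For the lower bound, the runs and cells of Lemma 10 give
$$U_r[X]\ge V_r[X]\ge\sum_{c\in\mathcal C}A_r(c)\ge\operatorname{lis}(R)-\xi-\gamma_r\sigma-\eta_r|X| .$$
Average over the hierarchies, and use (11), (4) and $\gamma_r\le5$:
$$
\begin{aligned}
\operatorname{lis}(R)-A_{r+1}(R)
&\le7\eta|X|+\gamma_r\bigl(0.98\operatorname{loss}(R)+4\eta|X|\bigr)+\eta_r|X|\\
&\qquad+\tfrac1{500}\Bigl(\gamma_r\bigl(5\operatorname{loss}(R)+4\eta|X|\bigr)+\eta_r|X|\Bigr)\\
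&\le0.99\,\gamma_r\operatorname{loss}(R)+(1.002\,\eta_r+28\eta)|X|\\
&\le\gamma_{r+1}\operatorname{loss}(R)+\eta_{r+1}|X| .
\end{aligned}
$$
This proves (12) for $r+1$.

### Running time and error probability

Treat window computations and calls to Path as primitives. Above them are $O(\rho)$ efficient procedures, each calling only earlier ones. All sample sizes are fixed in advance. So every execution, whether or not its trials succeed, uses $\eta^{-O(\rho)}$ operations and primitive calls.

A primitive call uses at most $\mathrm{poly}\cdot\log^2n$ window trials, each taking $\mathrm{poly}\cdot\log\log n$ operations. Storing the random choices in a balanced search tree costs a further factor $O(\rho\log(1/\eta)+\log\log n)$. Since $1/\eta=(1/\tau)^{O(1)}/\delta$, the total time is at most
$$\eta^{-O(\rho)}\log^3n=(1/(\tau\delta))^{O(\log(1/\tau))}\log^3n .$$

Because $\rho\le\log_2(1/\eta)$, Lemma 5 applies with $m=\eta^{-O(\rho)}\le2^{O(\log^2(1/\eta))}$. For $C_0$ large enough, $2m\,2^{-1/\eta}\le0.05$. This proves Theorem 1. ∎

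### Proof of Corollary 2

For part 1, use Theorem 1 with both parameters equal to $\delta/2$. For part 2, use part 1 with $\delta=\epsilon\lambda/2$.

For part 3, run Theorem 1 with parameters $(\tau/3,2^{-j})$ for $j=1,2,\dots$. Let $d_j$ be the median of $1-A/n$ over $O(j)$ independent runs, enough to make the failure probability at most $2^{-j}/4$. With probability at least $3/4$, for all $j$,
$$\varepsilon_f\le d_j\le(1+\tau/3)\varepsilon_f+2^{-j}.$$
Output the first $d_j$ with $2^{-j}\le\tau d_j/3$. It satisfies
$$\varepsilon_f\le d_j\le\frac{1+\tau/3}{1-\tau/3}\,\varepsilon_f\le(1+\tau)\varepsilon_f .$$
The process stops no later than the first $j$ with $2^{-j}\le\tau\varepsilon_f/3$, which gives the time bound. ∎

## 7. Removing adaptivity: proof of Theorem 3

Use the algorithm of Theorem 1 with both parameters equal to $\delta/2$. It reads $f$ only at positions drawn uniformly from integer intervals of length at most $n/\eta$. Positions outside $[n]$ need no query. The number of draws is at most some $m_0=\eta^{-O(\rho)}\log^3n$. We show that a small set chosen in advance contains all these positions.

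**Pools.** Call an interval *standard* if it has the form $(a2^i,(a+2)2^i]$, with $a$ and $i\ge0$ integers, and has length at most $4n/\eta$. Assign to each interval $I$ of length at most $n/\eta$ a standard interval $\bar I\supseteq I$ with $|\bar I|\le4|I|$.

Give each standard interval an independent infinite sequence of uniform samples. Its first $400m_0$ terms form its *pool*. To draw from $I$, read unused terms of the sequence of $\bar I$ until one lies in $I$.

This simulates the algorithm exactly, and it reads at most $4m_0$ terms in expectation. We abort if a pool is exhausted. By Markov's inequality this has probability at most $0.01$.

**The query set.** Say that $x$ is *near* $I$ if $\operatorname{dist}(x,I)\le2M|I|$. Put $\Pi_0=\{1\}$. Let $\Pi_{d+1}$ consist of $\Pi_d$ together with the pools of all standard intervals near which some element of $\Pi_d$ lies. These sets do not depend on $f$. A position is near $O(M\log(n/\eta))$ standard intervals, so
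$$|\Pi_{d+1}|\le\eta^{-O(\rho)}\log^4n\cdot|\Pi_d| . \tag{14}$$

Call $I$ *$d$-anchored* if some element of $\Pi_d$ is near it. Then $\bar I$ is also $d$-anchored. So every draw from $I$, whether new or stored, lies in $\Pi_{d+1}$. The following facts cover all intervals from which the algorithm draws.

1. The interval $[n]$ is $0$-anchored.
2. If $x\in\Pi_d$, all candidates for $W(x)$ and all pieces containing $x$ are $d$-anchored, since they contain $x$.
3. The blocks used to subdivide such a piece, of level $j\ge2$, have length at least $B^{j-1}$. They lie within distance $B^{j+1}$ of $x$, so they too are $d$-anchored.
4. Every run of a node on $\mathrm{Path}(x)$, and in particular every slot, is $(d+1)$-anchored. At levels 0 and 1, the run is within distance $B^2$ of $x$. At higher levels, it is either the whole node or is adjacent to a cut drawn from a block in item 3.
5. If a run $I$ is $d$-anchored, its columns are $(d+1)$-anchored. Indeed, constructing the net makes a draw from $I$, and every column has length at least $|I|/(2M)$.

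Windows and Path are evaluated only at drawn positions. Nodes are found only through Path. Every box other than the initial one has a column of a run as its interval of positions.

By induction along a chain of calls, the anchoring index therefore increases by $O(1)$ per call. Chains have length $O(\rho)$, so all draws lie in $\Pi_d$ for some fixed $d=O(\rho)$.

Query all of $\Pi_d\cap[n]$ in advance, and then run the simulation. It succeeds with probability at least $0.94$. By (14), the number of queries is at most
$$\eta^{-O(\rho^2)}(\log n)^{O(\rho)}=2^{O(\log^3(1/\delta))}(\log n)^{O(\log(1/\delta))}.\qquad∎$$
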